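# Exact Bipartite Matching with Almost Linearly Many Demand Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to a subpolynomial factor, the number of demand queries needed to compute a maximum bipartite matching. Nisan [SODA 2021] gave an upper bound of $O(n^{3/2})$ and a lower bound of $\Omega(n)$, and posed closing this gap as the main open problem of the model.

**Maximum matching.** A deterministic algorithm finds a maximum matching and a minimum vertex cover with $n^{1+o(1)}$ demand queries, all made to left vertices.

**Unit-demand auctions.** For $n$ bidders with integer values in $[0,W]$ over $n$ items, a deterministic algorithm finds an optimal allocation, Walrasian prices and the VCG payments with $n^{1+o(1)}\log(2W)$ demand queries.

**Minimum-cost flow.** Both results follow from a self-improvement theorem for minimum-cost flow in networks with hidden arcs. An algorithm with query exponent $1+\alpha$ yields one with exponent $1+\alpha/(1+\alpha)$.

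## 1 Introduction

An auctioneer has $n$ items to allocate among $n$ bidders, each of whom wants one item. Verifying a proposed allocation and equilibrium prices takes about one question per bidder. We ask how many more questions it takes to find them.

**The Demand Query Model.** In the unweighted model [Nis21], the input is a bipartite graph with $n$ vertices on each side. A query names a left vertex and an ordering of the right side, and receives the earliest neighbour in that ordering.

In the weighted model, bidder $i$ has an integer value $v_{ij}\in[0,W]$ for item $j$. A query shows one bidder nonnegative prices $p$. She names an item maximising $v_{ij}-p_j$, or takes nothing if that is at least as good. Ties are broken arbitrarily. In both models only queries are counted.

**Exact Bipartite Matching.** Nisan combined an ascending auction with augmenting paths to obtain $O(n^{3/2})$ queries, and asked whether this can be improved [Nis21, Open Problem 1]. Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai [BBEMN22] then showed that $O(n\log^2 n)$ bits suffice in two-party communication. Their cutting-plane method needs $O(n\log n)$ violated edges. Finding a single one, however, may take a query to every bidder, and the demand-query complexity heads their list of open problems.

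Mehra, Mukhopadhyay and Shah [MMS26] recently raised the possibility that demand queries are inherently weaker than communication for exact matching. We show that the two differ by at most a subpolynomial factor.

### 1.1 Our results

**Theorem 1 (Maximum matching).** *A deterministic algorithm finds a maximum bipartite matching and a minimum vertex cover using $n^{1+o(1)}$ demand queries.*

The exponent is optimal even for randomised algorithms, since distinguishing the empty graph from a single edge takes $\Omega(n)$ queries.

**Theorem 2 (Unit-demand auctions).** *A deterministic algorithm finds a maximum-weight matching, Walrasian prices and the VCG payments using $n^{1+o(1)}\log(2W)$ demand queries.*

Theorem 1 transfers to two other models with a logarithmic loss. A Demand-OR query asks whether a left vertex has a neighbour in a given set, and binary search simulates a demand query. On a shared blackboard with one player per bidder, everyone can compute the next query, so only its answer is written.

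| Problem | Cost measure | Previous bound | This work |
|---|---|---|---|
| Maximum matching | Demand queries | $O(n^{3/2})$ [Nis21] | $n^{1+o(1)}$ |
| Maximum matching | Demand-OR queries | $O(n^{3/2}\log n)$ [Nis21] | $n^{1+o(1)}$ |
| Maximum matching | $n$-party blackboard bits | $O(n^{3/2}\log n)$ [Nis21] | $n^{1+o(1)}$ |
| Maximum-weight matching | Demand queries | None below $n^{3/2}$ | $n^{1+o(1)}\log(2W)$ |

Both theorems come from a result about networks in which the arcs among $N$ *terminals* are hidden. A *probe* asks one terminal for an outgoing arc shorter than a threshold that may depend on the head. Section 3 gives the definitions.

**Theorem 3 (Self-improvement).** *Let $0<\alpha\le1$. If minimum-cost flow can be solved deterministically with $N^{1+\alpha}n^{o(1)}$ probes, then it can be solved deterministically with $N^{1+\alpha/(1+\alpha)}n^{o(1)}$ probes.*

Reading the whole network gives $\alpha=1$. Iteration gives $1/2,1/3,1/4,\dots$.

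We make no claim about running time, and our $o(1)$ is not explicit. Whether $n\operatorname{polylog} n$ queries suffice is left open.

### 1.2 Related Work

Ascending auctions for unit-demand bidders go back to Demange, Gale and Sotomayor [DGS86]. The number of rounds needed for approximate matching is studied in [DNO14, ANRW15, BO17, Nis21, MMS26]. Our algorithm is highly adaptive.

As in [BBEMN22], our outer loop cuts down a convex set of dual solutions. Its progress measure uses distances to random sets, as in Bourgain's embedding [Bou85]. Its repair step is related to local cut improvement [AL08, OZ14].

Reducing flow problems to acyclic networks is the idea behind the *DAG projections* of Haeupler, Jiang and Saranurak [HJS26a], who also obtained a cost-preserving version [HJS26b]. Section 6 proves a deterministic version that works with hidden arcs. It draws on several known techniques:

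- star shortcuts [BBLST25];
- length-constrained directed expanders [HLSW25];
- overlapping decompositions [HJS25, Li25];
- the entropy analysis of the cut-matching game [KKOV07, BPS20];
- multiplicative weights for flows [GK07].

The main new step is the algorithm for acyclic networks in Sections 4 and 5.

### 1.3 Organisation

Section 2 outlines the proof and Section 3 sets up the model. Section 4 gives a local flow routine, which Section 5 uses to solve acyclic networks approximately. Section 6 removes acyclicity. Section 7 obtains exact solutions and proves Theorems 1–3.

## 2 Technical overview

### 2.1 Repairing a dual solution

Scanning all terminals for violated arcs costs $O(N)$ probes, and may reveal only one. We want each scan to achieve as much as $a$ ordinary cutting-plane steps, for a parameter $a$.

Given a candidate dual solution, we try to repair it by changing about $a$ terminals. If the repair succeeds, we have an approximately optimal dual solution. If it fails, we obtain a flow along violated *paths*, whose endpoints are spread over about $a$ terminals. A suitable progress measure shows that this happens only about $N/a$ times.

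### 2.2 Keeping the repair local

The repair is a flow problem on about $a$ terminals, but we do not know which ones. Discovering them requires following arcs backwards, and one backward step can cost $N$ probes.

In an acyclic network, we can discover them by sweeping the topological order. Terminals already discovered are handled by the assumed exact algorithm. Every other terminal is examined only $n^{o(1)}$ times. Up to subpolynomial factors, the total cost is

$$\frac Na\left(N+a^{1+\alpha}\right).$$

Taking $a=N^{1/(1+\alpha)}$ gives the exponent in Theorem 3.

### 2.3 Cycles and exactness

To handle cycles, we list copies of the vertices in an order that every short path can follow, provided it may jump through well-connected clusters. Building this order requires solving flow problems with short paths. Repeating the order $n^{\varepsilon}$ times accommodates longer paths, so constantly many stages suffice. Finally, a primal–dual iteration turns subpolynomial approximations into exact solutions.

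## 3 Preliminaries

**Notation.** Throughout, $n$ is sufficiently large and networks have $n^{O(1)}$ vertices and arcs. We write $\widehat O(x)$ for $xn^{o(1)}$. Each statement holds for every fixed polynomial bound on sizes and integer data, and the $o(1)$ may depend on that bound. For a nonnegative vector $w$, let $|w|$ be the sum of its entries.

**Hidden networks.** A *network* $G=(V,E)$ has arc lengths $\ell_e\ge0$ and capacities $c_e\in[0,\infty]$. Each arc is public or hidden. Hidden arcs have infinite capacity and join vertices in a public set of $N$ *terminals*, with at most one hidden arc per ordered pair.

A *probe* specifies a terminal $u$ and an upper threshold, strict or not, for each terminal $v$. It returns a hidden arc $uv$ whose length meets the threshold, together with that length, or reports that there is none. An arc is *known* if it is public or has been returned.

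We will copy and delete vertices, add public arcs, and transform hidden lengths by public nondecreasing functions. These functions may depend on the endpoints, and the value $\infty$ deletes an arc. A probe in such a derived network costs one probe in the original. Acyclic networks always come with a public topological order.

**Flows and prices.** A flow $f$ assigns amounts $f_Q$ to paths $Q$. Its *congestion* is the largest ratio of load to capacity. *Prices* are nonnegative numbers $p_e$ that vanish on arcs of infinite capacity, and their *cost* is $c\cdot p$. We write $\ell(Q)$ and $p(Q)$ for sums along $Q$.

**Definition 3.1.** In *minimum-cost flow*, the lengths, finite capacities and supplies are polynomially bounded integers, and the supplies can be routed on public arcs. The output is an integral optimal flow on known arcs and an integral optimal dual solution. Call $\alpha$ *admissible* if this problem can be solved deterministically with $\widehat O(N^{1+\alpha})$ probes.

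**Definition 3.2.** In *flow-or-cut*, we are given a network with real data, vertices $s,t$, a radius $R>0$ and a target $k>0$. For some *slack* $\beta=n^{o(1)}$, we must output one of the following.

- **Flow:** an $s$–$t$ flow of value $k$ on known arcs, with congestion at most $\beta$ and path lengths at most $\beta R$.
- **Cut:** prices $p$ of cost at most $k$ such that $p(Q)\ge1$ for every $s$–$t$ path with $\ell(Q)\le R$.

A cut of cost $\widehat O(k)$ is enough, since we can lower the target and scale up the flow.

**Lemma 3.3.** *Distances from one source, under integer lengths in $[0,H]$, can be computed with $O(N\log(2N)\log(nH))$ probes. The lengths reported by the probes are not needed.*

*Proof.* Run Dijkstra's algorithm. The *offer* of a set $U$ of settled terminals to an unsettled terminal $v$ is the minimum of $d(u)+\ell_{uv}$ over hidden arcs from $U$.

Given a threshold for each $v$, we can list up to $m$ terminals whose offers meet their thresholds using $|U|+m$ probes. Binary search on the pair (offer, index) therefore identifies the $|U|$ best targets. A simultaneous binary search finds their offers. Together these cost $O(|U|\log(nH))$ probes.

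Keep the settled terminals in groups given by the binary expansion of their number, and compute such a list whenever a group is formed. A group of size $2^i$ is merged away once $2^i$ further terminals are settled. Until then, its list contains its best remaining offer. Each terminal joins $O(\log(2N))$ groups. ∎

**Lemma 3.4.** *Given a cut $p$, using $\widehat O(N)$ probes we can find $z\in[0,1]^V$ with $z_s=1$, $z_t=0$ and $z_u-z_v\le2(\ell_e/R+p_e)$ for every arc $e=uv$.*

*Proof.* Round $\min\{1,\ell_e/R+p_e\}$ down to a multiple of $1/(2|V|)$, and compute the distances $d$ from $s$. Then $d(t)\ge1/2$. Take $z=\max\{0,1-2d\}$. ∎

## 4 Spreading Flow in an Acyclic Network

In this section and the next, $\alpha\in(0,1]$ is admissible.

**Theorem 4.** *There is an integer $\gamma=n^{o(1)}$ with the following property. Suppose we are given an acyclic network, a set $X$ of terminals, an integer $1\le a\le N$, a radius $r>0$ and a nonzero stock $w\ge0$ on the vertices. Using $\widehat O(N+(|X|+a)^{1+\alpha})$ probes, we can find one of the following.*

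*(a) A flow on known arcs of value at least $|w|/\gamma$, congestion at most $\gamma$ and path lengths at most $\gamma r$. It takes at most $w_v$ from each vertex $v$. It ends at terminals outside $X$, each receiving at most $|w|/a$.*

*(b) Prices $q$ of cost at most $\gamma r|w|$, and $\Delta\in[0,r]^V$ with $\Delta_u-\Delta_v\le\ell_e+q_e$ for every arc $e=uv$. The vertices with $\Delta_v=r$ hold at least a third of the stock. At most $a$ terminals outside $X$ have $\Delta_v>0$.*

*The same holds for the reversed network, using probes to the original one.*

### 4.1 The Algorithm

**Rounding.** Let $D=100n(|V|^2+|E|)$, and choose the unit of flow so that $|w|=F:=aD$. Round stocks and capacities down to integers, and treat capacities above $F$ as infinite. Delete arcs of length at least $r$, and round other lengths down to multiples of $r/|V|$.

Undoing the rounding adds at most $r$ to a path length. Prices may be capped at $r$, so it adds at most $r|E|$ to their cost. Both losses are harmless.

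Each terminal outside $X$ has *room* to absorb $D$ units. Other vertices have no room. A vertex is *full* if it has no room left, so at most $|X|+a$ terminals are ever full.

We maintain prices $q$, initially zero, which only increase. A path $Q$ is *open* if $\ell(Q)+q(Q)<r$. Single vertices count as paths.

**Two ways to move stock.** Each operation below moves stock towards given requests. Each call uses a fresh copy of the capacities.

*Transfer* works inside a set $O$ of full vertices. It finds an integral flow $f$ from the stock to the requests that maximises $\sum_Q f_Q(r-\ell(Q))$. This is minimum-cost flow with a public bypass arc of length $r$, and the paths used have length at most $r$.

Add the optimal dual arc prices to $q$. By duality they cost at most $r|f|$. By complementary slackness, no open path inside $O$ now leads from remaining stock to an unmet request.

*Cross* works between two disjoint vertex sets. It greedily moves stock along single arcs until no further move is possible, and adds $r$ to the price of each saturated arc. These prices cost at most $r$ per unit moved, and no open arc leads from remaining stock to an unmet request.

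Each probe in Cross exhausts a stock or a request, or finishes with the probed vertex. Its cost is therefore linear in the number of terminals involved.

Both operations work equally well in the reversed network.

**Relaying.** Let $M$ be a vertex set. A *feeder* supplies part of given requests on $M$. A *drain* consumes part of a given stock on $M$. The procedure $\mathrm{Relay}(M,\text{feeder},\text{drain})$ starts with all of $M$ active. For $j=0,\dots,J-1$, where $J=\lceil\log_2F\rceil+2$, it does the following.

1. Each active vertex requests $2^j$ units from the feeder.
2. The drain is called on the units just supplied. Leftovers are discarded.
3. A vertex becomes inactive if it was *refused*, meaning that its request was not fully met, or *blocked*, meaning that it had leftovers.

The last request exceeds $F$, so every vertex is eventually refused or blocked. A vertex that stops in round $j$ has already passed on $2^j-1$ units and discards at most $2^j$. Hence

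$$\text{units supplied}\le2\cdot\text{units drained}+|M|.\tag{1}$$

**The recursion.** Put $\Lambda=\lceil2^{\sqrt{\log n}}\rceil$. The procedure $\mathrm{Push}(I,w)$ takes an interval $I$ of the topological order and a stock on $I$.

If $I$ is a single vertex, it absorbs as much stock as its room allows. Otherwise, split $I$ evenly into at most $\Lambda$ consecutive intervals $I_1,I_2,\dots$. For each $i$ in turn:

1. Let $O$ be the set of full vertices in $I_1\cup\dots\cup I_{i-1}$.
2. Define a feeder *Deliver* for $I_i$. It first serves each request from the stock $w$ at the same vertex. It then runs $\mathrm{Relay}(O,\mathrm{Transfer},\mathrm{Cross})$, where Transfer draws on $w$ and Cross serves the remaining requests in $I_i$.
3. Run $\mathrm{Relay}(I_i,\mathrm{Deliver},\mathrm{Push}(I_i,\cdot))$.

The algorithm calls $\mathrm{Push}(V,w)$. Its recursion depth is $h=O(\sqrt{\log n})$.

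### 4.2 Helper Lemmas

**Lemma 4.1.** *After $\mathrm{Push}(I,w)$, no open path inside $I$ leads from remaining stock to a vertex with room.*

*Proof.* Stocks and rooms only decrease and prices only increase, so every statement of this form persists once established. The claim is clear for a single vertex. Otherwise, we prove it for $I_1\cup\dots\cup I_i$ after step $i$, by induction on $i$.

A counterexample must end in $I_i$. Let $v$ be its first vertex there. Its prefixes are open, so by induction all its earlier vertices lie in $O$. If $v$ was blocked in the relay on $I_i$, the suffix from $v$ contradicts the lemma for the recursive call.

So some call to Deliver refused $v$. Then $v$ has no stock left, and hence it has a predecessor $u\in O$ on the path. In the relay inside that call, $u$ was refused or blocked. In the first case, the prefix ending at $u$ is not open. In the second, the arc $uv$ is not open. Both are contradictions. ∎

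**Lemma 4.2.** *The algorithm uses $\widehat O(N+(|X|+a)^{1+\alpha})$ probes. Its movements have congestion $n^{o(1)}$. Each unit travels at most $2hr$, and $c\cdot q\le2hrF$.*

*Proof.* Push is called at most $J^h=n^{o(1)}$ times on any interval. Each call directly performs at most $2\Lambda J^2$ Transfer and Cross operations. An arc lies inside at most one interval per depth, which gives the congestion bound.

Cross costs a constant per terminal of its interval. Transfer involves only the full terminals of its interval. Intervals of equal depth are disjoint, so summing gives the probe bound.

A unit takes part in at most one Transfer and one Cross at each depth. This gives the last two bounds. ∎

### 4.3 Proof of Theorem 4

Apply (1) to both relays. Step $i$ of Push consumes at most four times as much stock as its recursive calls, plus $3J|V|$. There are $\widehat O(|V|)$ such steps in total. Therefore

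$$\text{stock consumed}\le4^h\cdot\text{units absorbed}+\widehat O(|V|^2).$$

If fewer than $F/3$ units remain, then at least $F/(2\cdot4^h)$ were absorbed. Their trajectories give outcome (a).

Otherwise, let $B$ be the set of vertices with remaining stock, and put

$$\Delta_v=\max\{0,\ r-\operatorname{dist}_{\ell+q}(B,v)\}.$$

By Lemma 4.1, every vertex with $\Delta_v>0$ is full. So $\Delta$ has the properties in (b), and it can be computed within the full vertices.

One more minimum-cost flow does this, in either orientation. Give each full vertex unit demand. Join a new source to $B$ at length zero, and to every full vertex at length $r$. The optimal dual solution gives the distances truncated at $r$. ∎

## 5 Flow or Cut in an Acyclic Network

**Theorem 5.** *Flow-or-cut in acyclic networks can be solved deterministically with $\widehat O(N^{1+\alpha/(1+\alpha)})$ probes.*

### 5.1 The Algorithm

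Scale lengths so that $R=1/4$, and put $a=\lceil N^{1/(1+\alpha)}\rceil$. Add terminals $s_1,\dots,s_{N'}$ and $t_1,\dots,t_{N'}$, with uncapacitated zero-length arcs $s_is$ and $tt_i$. Here $N'=\widehat O(N)$ exceeds the bound on $|X|$ in Lemma 5.3. That bound depends only on $a$, $n$ and the polynomial bound on the network size. Set

$$\eta=\frac1{8|V|},\qquad L=\lceil\log_2(8/\eta)\rceil,\qquad\theta=1-\frac1L.$$

Let $\mathcal K$ be the set of pairs $(z,p)$, with all entries in $[0,1]$, such that:

- $z_{s_i}=1$ and $z_{t_i}=0$ for all $i$;
- $p$ is a price vector of cost at most $k$;
- $z_u-z_v\le\ell_e+p_e$ for every known arc $e=uv$.

This compact convex set shrinks as arcs become known.

A *link* between terminals $u,v$ is a pair $A,B$ of affine functions, nonnegative on $\mathcal K$, such that $A-B-(z_u-z_v)$ is constant. Initially each terminal $u$ is linked to $t_1$ by $A=z_u$ and $B=0$. A known path $Q$ from $u$ to $v$ defines the link

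$$A=p(Q),\qquad B=\ell(Q)+p(Q)-z_u+z_v.$$

At a point $x\in\mathcal K$, give each link the length $A^\theta+B^\theta$. Let $d_x$ be the resulting undirected shortest-path distance on the terminals. It is at most $2$, and we put $d_x(u,\varnothing)=2$.

Let $S_j$ contain each terminal independently with probability $2^{-j}$. Define

$$\Psi(x)=\sum_{u}\sum_{j=1}^{L}\mathbb E\ln\bigl(\eta+d_x(u,S_j)\bigr).$$

The *centre* is a maximiser of $\Psi$ on $\mathcal K$. Finding it needs no probes and no random choices.

**Definition 5.1.** A *refutation of weight $m$* of the centre $(y,p)$ is a weighted family of known paths between terminals, with two properties. First, the paths having any given terminal as an endpoint have total weight at most one. Second, for every $(z',p')$ in the updated set $\mathcal K$, the paths $Q:u\to v$ satisfying

$$\ell(Q)+2p'(Q)+\eta/8\le y_u-y_v\tag{2}$$

have total weight at least $m$.

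While $\mathcal K$ is nonempty, the algorithm applies Lemma 5.3 to the centre. It either outputs a cut or adds the links of a refutation.

### 5.2 Helper Lemmas

**Lemma 5.2.** *Adding a refutation of weight $m$ empties $\mathcal K$ or decreases $\max_{\mathcal K}\Psi$ by $\Omega(m/L^5)$.*

*Proof.* Let $(y,p)$ and $(z',p')$ be the old and new centres, and put $\Delta=z'-y$. Consider three distances:

- $d$ uses the old links at the old centre;
- $d'$ uses all links at the new centre;
- $\bar d$ uses the old links at the midpoint of the two centres.

For a terminal $w$ and a set $S$, let $D,D',\bar D$ be $\eta$ plus the corresponding distances from $w$ to $S$.

**Strict concavity.** If $x\in S$ is nearest to $w$ under $\bar d$, we claim that

$$\bar D\ge\frac{D+D'}2+\Omega\!\left(\frac{(\Delta_w-\Delta_x)^2}{L\bar D}\right).\tag{3}$$

List the affine functions on a $\bar d$-shortest path from $w$ to $x$. Let $a_i,b_i$ be their values at the two centres, and let $m_i=(a_i+b_i)/2$. Omit terms with $m_i=0$. Since $m_i^\theta\le2$, we have $m_i\le4$. Taylor's theorem gives

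$$m_i^\theta-\frac{a_i^\theta+b_i^\theta}2\ge\frac{\theta(1-\theta)}8(a_i-b_i)^2(2m_i)^{\theta-2}=\Omega\!\left(\frac{(a_i-b_i)^2}{Lm_i^\theta}\right).$$

Also $\sum_i|a_i-b_i|\ge|\Delta_w-\Delta_x|$ and $\sum_im_i^\theta\le\bar D$. Summing and applying Cauchy–Schwarz proves (3).

Put $Y_w(S)=\ln(\bar D^2/(DD'))$, which is zero when $S$ is empty. By (3),

$$Y_w(S)\ge\left(1-\frac{D'}{\bar D}\right)^2
\qquad\text{and}\qquad
Y_w(S)=\Omega\!\left(\frac{(\Delta_w-\Delta_x)^2}{L\bar D^2}\right).\tag{4}$$

The first bound uses $D\le2\bar D-D'$. The second uses $DD'\le(D+D')^2/4$.

Let $g_w=\sum_j\mathbb E\,Y_w(S_j)\ge0$. The midpoint lies in the old set $\mathcal K$, so its value is at most the old maximum. Hence $\sum_wg_w$ is at most the decrease in the maximum. It suffices to show that $g_u+g_v=\Omega(L^{-5})$ for each path satisfying (2), and then sum with the weights.

**One path.** Put $\tau=\Delta_v-\Delta_u$. By (2), the link of the path has $A+B\le\tau-\eta/8$ at the new centre. Thus

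$$\tau\ge\eta/8\ge2^{-L},\qquad d'(u,v)\le2\tau^\theta\le4\tau.$$

Let $\rho=\bar d(u,v)$, which is positive because $\tau>0$. Let $U(r)$ be the set of terminals within $\bar d$-distance $r$ of $\{u,v\}$.

For any $\sigma>0$, some $r\in\{0,\sigma,\dots,(L-1)\sigma\}$ has $|U(r+\sigma)|\le2|U(r)|$. Choose $j$ with $2^{j-1}<|U(r+\sigma)|\le2^j$. With probability at least $1/16$, the set $S_j\cap U(r+\sigma)$ consists of one point $x$, and $x\in U(r)$. Consider this event in two cases.

*Case 1: $\rho\ge32L\tau$.* Take $\sigma=\rho/(4L)$. One of $u,v$ is within $r$ of $S_j$, and the other is at distance at least $r+\sigma$. Their values of $\bar D$ differ by at least $\sigma$, while their values of $D'$ differ by at most $4\tau\le\sigma/2$. So one of them has $|\bar D-D'|\ge\sigma/4$. Since $\bar D\le3\rho$, the first bound in (4) is $\Omega(L^{-2})$.

*Case 2: $\rho<32L\tau$.* Take $\sigma=\rho$. Then $x$ is the nearest point of $S_j$ to both $u$ and $v$. Some $w\in\{u,v\}$ has $|\Delta_w-\Delta_x|\ge\tau/2$. Since $\bar D\le\eta+L\rho=O(L^2\tau)$, the second bound in (4) is $\Omega(L^{-5})$. ∎

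**Lemma 5.3.** *Given the centre $(y,p)$, using $\widehat O(N+a^{1+\alpha})$ probes we can find either a refutation of weight $a/(2\gamma^2)$, or prices $\bar p$ of cost $\widehat O(k)$ with $\ell(Q)+\bar p(Q)\ge3/4$ for every $s$–$t$ path $Q$.*

*Proof.* With $O(N+N')$ probes, greedily find a maximal matching of hidden arcs $uv$ with $y_u-y_v>\ell_{uv}+\eta$. If it has at least $a$ arcs, it is a refutation. Otherwise, let $X$ be its set of endpoints, and lengthen every arc by $\eta$.

Start with $z=y$ and $\bar p=p$. Both $X$ and $\bar p$ will only grow. Call terminals outside $X$ *fixed* and all other vertices *loose*. We keep $z=y$ on fixed vertices. Define the reduced lengths

$$\lambda_e=\ell_e+\bar p_e-z_u+z_v\qquad(e=uv).$$

An arc between two fixed vertices always has $\lambda_e\ge0$.

Process the dyadic intervals of the topological order from small to large, one level at a time. Before a level, $z\in[0,1]^V$, and all arcs inside either half of each interval have $\lambda_e\ge0$. We must repair the arcs crossing from its left half to its right half.

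**Bridges.** Assign each crossing arc with a loose endpoint to such an endpoint, preferring the tail. Give every loose vertex $x$ a temporary twin $x'$ that takes over the arcs assigned to $x$.

- If $x$ is in a left half, put $x'$ at the front of the corresponding right half. Set $z_{x'}=0$ and add a *bridge* $x\to x'$.
- If $x$ is in a right half, put $x'$ at the end of the corresponding left half. Set $z_{x'}=1$ and add a bridge $x'\to x$.

Twins of terminals belong to $X$. The left halves together now form an acyclic network with nonnegative lengths $\lambda$, and so do the right halves.

The *gap* of a bridge $uv$ is $z_u-z_v$, initially at most one. We will only lower $z$ on the left and raise it on the right. Thus gaps never increase, and unassigned crossing arcs keep $\lambda_e\ge0$.

**Halving the gaps.** Take $\delta=1,1/2,\dots$ while $\delta>\eta$. Suppose all gaps are at most $\delta$, and call a bridge *active* if its gap exceeds $\delta/2$. Put

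$$r=\frac{\delta}{8\gamma},\qquad F=\frac{32\gamma^3k}{\delta}.$$

While some bridge is active, do the following.

1. Divide $F$ units of stock equally among the heads of the active bridges. Apply Theorem 4 to the right halves. In outcome (b), add $\Delta$ to $z$.
2. If the outcome was (a), place at the tail of each bridge the amount sent from its head. Apply Theorem 4 to the reversed left halves. In outcome (b), subtract $\Delta$ from $z$.

After either outcome (b), add $q$ to $\bar p$ and add the moved terminals to $X$. Reduced lengths within the halves remain nonnegative.

Such an outcome lowers by $r$ the gaps of at least a $1/(3\gamma)$ fraction of the active bridges. A bridge needs at most $4\gamma$ reductions to become inactive. The total number of reductions still needed therefore shrinks by a factor $1-1/(12\gamma^2)$. So the loop has $O(\gamma^2\log n)$ iterations.

**Two flows give a refutation.** Suppose both calls return (a). Join their flows across the bridges, and identify twins with their originals. This gives a flow $f$ between fixed terminals, of value at least $F/\gamma^2$ and congestion at most $\gamma$. Each terminal is an endpoint of at most $F/a$ units. Every path $Q:u\to v$ satisfies

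$$\ell(Q)-y_u+y_v\le2\gamma r-\delta/2=-\delta/4.$$

For any $(z',p')\in\mathcal K$, we have $\sum_Qf_Qp'(Q)\le\gamma k$. So the paths with $p'(Q)>\delta/16$ carry at most $F/(2\gamma^2)$. All other paths satisfy (2). The weights $af_Q/F$ give the required refutation.

**Completing the repair.** If no refutation appears, all gaps become at most $\eta$. Delete the twins, lengthen the crossing arcs by another $\eta$, and clip $z$ to $[0,1]$. Clipping preserves $\lambda_e\ge0$ and the values at fixed vertices. This completes the level.

Over all levels, outcome (b) occurs $O(\gamma^2\log^3n)$ times. Each occurrence adds at most $a$ terminals to $X$ and at most $4\gamma^3k$ to the cost of $\bar p$. Hence $|X|=\widehat O(a)$ and $c\cdot\bar p=\widehat O(k)$. The probe bound follows from Theorem 4.

By the choice of $N'$, some $s_i$ and some $t_j$ are still fixed. Extend an $s$–$t$ path $Q$ to these terminals and sum $\lambda_e\ge0$ along it. In the original lengths, this gives $1\le\ell(Q)+2\eta|V|+\bar p(Q)$. ∎

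### 5.3 Proof of Theorem 5

The values of $\Psi$ lie in a range of size $\widehat O(N)$. By Lemma 5.2 there are $\widehat O(N/a)$ refutations, so the total number of probes is

$$\widehat O\!\left(\frac Na\left(N+a^{1+\alpha}\right)\right)=\widehat O\!\left(N^{1+\alpha/(1+\alpha)}\right).$$

If Lemma 5.3 returns prices, then $2\bar p$ is a cut of cost $\widehat O(k)$.

If $\mathcal K$ becomes empty, no prices of cost at most $k$ give $\ell(Q)+p(Q)\ge1$ on every known $s$–$t$ path. By linear programming duality, the known arcs carry a feasible flow with $\sum_Qf_Q(1-\ell(Q))\ge k$. Its paths of length at most $1=4R$ carry at least $k$ units. ∎

## 6 From Acyclic to General Networks

Put $\alpha'=\alpha/(1+\alpha)$ and fix $\varepsilon>0$.

**Theorem 6.** *Flow-or-cut in general networks can be solved deterministically with $\widehat O(n^{3\varepsilon}N^{1+\alpha'})$ probes.*

In this section, capacities and prices are placed on vertices. Subdividing public arcs and splitting vertices convert between the two forms, at most doubling $N$. In Lemma 3.4, a vertex price is charged to the arcs entering that vertex.

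Delete arcs longer than $R$, round the other lengths up to positive multiples of $R/|V|$, and double the radius. After scaling, lengths are positive integers and the radius is polynomial.

Let $\mathsf H(R)$ be the statement that Theorem 6 holds for positive integer lengths and radii at most $R$. We will increase $R$ in stages.

Within a stage, we may assume that capacities are finite and within a polynomial ratio of one another. Indeed, delete vertices of capacity below $k/(4|V|)$ at price one, and cap the other capacities at $k$. A cut of cost $k/4$ places total price at most $1/4$ on capped vertices. Dropping those prices and doubling the rest gives a cut for the original capacities. We scale so that $1\le c_v\le n^{O(1)}$.

### 6.1 Helper Lemmas

**Definition 6.1.** A *hub of length $\lambda$* in $C\subseteq V$ is a vector $h\ge0$ on $C$ with the following property. For all $0\le g,g'\le h$ with $|g|=|g'|$, the known arcs in $G[C]$ carry a flow from $g$ to $g'$ with congestion $n^{o(1)}$ and total length at most $\lambda|g|$.

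**Lemma 6.2.** *Assume $\mathsf H(R)$ with $R\ge48$. Let $0\le w\le2c$ be nonzero weights on $P\subseteq V$, and let $n^{-o(1)}\le\delta,\xi\le1/2$. With $n^{o(1)}$ flow-or-cut calls on the terminals of $P$, we can find one of the following.*

*(a) A hub $h\le w$ in $P$, of length $\widehat O(R)$, with $|h|\ge(1-\delta)|w|$.*

*(b) Prices $q$ of cost at most $\xi|w|$, and $z\in[0,1]^P$ with $z_u-z_v\le2(\ell_{uv}/R+q_v)$ on $G[P]$. The sets $\{z\ge2/3\}$ and $\{z\le1/3\}$ both have weight at least $\delta'|w|$, where $\delta'=\Omega(\delta^2/\log n)$.*

*Proof.* Represent all but $\delta|w|/10$ of the weight by an even, polynomial number $m$ of tokens of equal weight $\omega$. Put $\delta_1=\delta/4$.

**The game.** In round $i$, we choose a bisection $(A,B)$ of the tokens and obtain a doubly stochastic matrix $M_i$ supported on $(A\times B)\cup(B\times A)$. Let $M$ be the sum of the matrices so far. Continue while some set $S$ satisfies

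$$\delta_1m\le|S|\le m/2,\qquad M(S,\bar S)\le|S|/100,$$

and choose $A\supseteq S$.

Consider the doubly stochastic matrix $Z=\prod_i(I+M_i)/2$. Step $i$ moves at most $M_i(S,\bar S)/2$ mass out of $S$. So at least half the rows indexed by $S$ have mass at least $0.99$ on $S$.

The next round averages each such row with a distribution having mass at least $0.99$ on $B$. That distribution has no smaller entropy, so the entropy of the row increases by $\Omega(1)$. No row loses entropy, and the total is at most $m\ln m$. The game therefore lasts at most $T=O(\log n/\delta)$ rounds.

**Finding the matrices.** Give each token in $A$ supply $\xi\omega$, and each token in $B$ the same demand. Let $x$ be the total supply still unmatched.

Connect a new source to each $v\in P$ through a new vertex whose capacity is the unmatched supply at $v$. Connect $P$ to a new sink in the same way. New arcs have length one. Call flow-or-cut with radius $R$ and target $x/100$.

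A flow, divided by the slack, fractionally matches an $n^{-o(1)}$ fraction of the remaining supply. Repeat until at most $\delta_1m/(400T)$ tokens' worth remains. Do the same from $B$ to $A$, and complete $M_i$ with arbitrary *fake* entries.

Suppose instead that a call returns a cut. Apply Lemma 3.4. The supply at $v$ is at most $\xi w_v\le c_v$. So at most $x/10$ of the unmatched supply sits at vertices whose own price, plus that of their source connector, exceeds $1/10$. The rest sits at vertices with

$$z_v\ge1-2(2/48+1/10)\ge2/3.$$

Similarly, at least $9x/10$ of the unmatched demand has $z_v\le1/3$. This gives (b).

**Pruning.** Suppose the game ends. Let $M'$ be $M$ without its fake entries, and put $\phi=\delta_1/200$. The fake entries total at most $\phi m$, and $M(S,\bar S)=M(\bar S,S)$. Hence

$$M'(S,\bar S)\ge\phi m\quad\text{whenever}\quad\delta_1m\le|S|\le(1-\delta_1)m.\tag{5}$$

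Start with the set $U$ of all tokens. Repeatedly remove a set $S\subseteq U$ with $|S|\le|U|/2$ whose outgoing or incoming $M'$-weight within $U$ is below $\phi|S|$.

Let $S^+$ and $S^-$ be the unions of the sets removed for these two reasons. Every entry leaving $S^+$, or entering $S^-$, was counted at some removal. So each of these two boundaries has weight below $\phi m$. One removal takes at most $m/2$ tokens, so by (5) neither union ever reaches size $\delta_1m$.

Let $h$ be the weight of the remaining tokens. Then $|h|\ge(1-\delta)|w|$.

**Routing.** Give the graph on $U$ capacities $2M'/\phi$. Route any balanced supplies and demands, at most one per token, by shortest augmenting paths.

Every set $S$ with $|S|\le|U|/2$ always has residual capacity at least $|S|$ in each direction. Residual in-degrees and out-degrees are at most $4T/\phi$. Ball growing therefore bounds the residual diameter by $O(T\log m/\phi)=n^{o(1)}$.

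Replace each token arc by the flow paths that produced it, and scale by $1/\xi$. This shows that $h$ is a hub of length $\widehat O(R)$. ∎

For the rest of this section, put

$$\Lambda=n^{1/\log\log n},\qquad b=\lceil\sqrt{\log n}\rceil,\qquad\kappa=(3|V|)^{1/b}.$$

**Lemma 6.3.** *There is $\sigma=n^{o(1)}$ with the following property. Assume $\mathsf H(\sigma\rho)$, where $\rho\ge1$, and let $p\le2$ be nonzero prices. With $\widehat O(n^{3\varepsilon}N^{1+\alpha'})$ probes we can find:*

- *clusters $C_1,C_2,\dots\subseteq V$, with each vertex in at most $\kappa$ of them;*
- *hubs $h^i$ in $C_i$, of length $\widehat O(\rho)$, with $h^i_v\le c_vp_v$;*
- *prices $p'\le2$ with $c\cdot p'\le(c\cdot p)/\Lambda$.*

*The vertex sequence of every path $Q$ with $\ell(Q)\le\rho$ and $p'(Q)\le1$ splits into subpaths $Q_i\subseteq C_i$, in increasing order of $i$, such that*

$$\sum_{v\in Q_i}\left(p_v-h_v^i/c_v\right)\le1/2.\tag{6}$$

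*Proof.* Put $w_v=c_vp_v$ and $\delta=1/(6\kappa\Lambda)$. Choose an integer $D=n^{o(1)}$ with $(1-\delta')^D\le\delta/|V|$. Set

$$B=2^bD,\qquad\sigma=48B,\qquad\xi=\frac1{36BD\kappa\Lambda}.$$

Maintain an ordered list of pieces, initially just $V$, and process it in levels. A piece of weight at most $\delta|w|/|V|$ becomes a cluster with the zero hub. Apply Lemma 6.2 to every other piece, with radius $\sigma\rho$. In outcome (a), the piece becomes a cluster.

In outcome (b), divide the range from $1/3$ to $2/3$ into $B$ equal open bands. Choose a band $(t,t')$, and replace the piece by $\{z<t'\}$ followed by $\{z>t\}$. Add $12Bq$ to $p'$, which is initially zero. Both children lose a $\delta'$ fraction of the weight, so there are at most $D$ levels of splitting.

Along a path in the piece with $\ell\le\rho$ and $p'\le1$, the value of $z$ falls by less than $1/(3B)$. Once the path reaches $z\ge t'$, it stays in the second child. By induction, $Q$ splits in cluster order.

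**Choosing the bands.** Suppose a vertex lies in $\mu$ pieces, and $Y\le\mu$ of them duplicate it at the current level. Uniformly random bands give $\mathbb EY\le\mu/B$. Convexity gives

$$(\mu+Y)^b\le\mu^b(1+2^bY/\mu).$$

So some choice of bands increases $\sum_v\mu_v^b$ by a factor at most $1+1/D$. Make that choice. The sum stays below $3|V|$, and hence $\mu_v\le\kappa$. This also gives the probe bound.

Finally, add $2(p_v-h^i_v/c_v)$ to $p'_v$ for every $i$ and every $v\in C_i$. This ensures (6). The splits, the clusters from outcome (a), and the light clusters each contribute at most $|w|/(3\Lambda)$ to the cost. Capping $p'$ at $2$ does not change which paths have $p'(Q)\le1$. ∎

### 6.2 Building the acyclic network

A *word* is a sequence of letters. Each letter is either a copy of a vertex, or a hub with a set of *ports* in its support. A word defines an acyclic network as follows.

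- A copy of $v$ is a node of capacity $c_v$.
- Each arc $uv$ joins every copy of $u$ to every later copy of $v$, with its original length.
- A hub letter has an entrance node and an exit node for each port $v$, both of capacity $h_v$. Earlier copies of $v$ lead to its entrance, and its exit leads to later copies of $v$, at length zero.
- Within a hub letter, every entrance leads to every exit at the length of the hub.

Copies, entrances and exits *belong* to their vertex. The *multiplicity* of a word is the largest number of letters involving one vertex. The restriction $\mathcal W|_C$ of a word $\mathcal W$ deletes copies and ports outside $C$.

A *route* for a simple path $Q$ is a random path in this network, from a copy of the first vertex of $Q$ to a copy of the last. It uses only nodes belonging to vertices of $Q$. A node $e$ belonging to $v$ must be visited with probability at most $4c_e/c_v$. Routes appear only in the analysis.

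**Lemma 6.4.** *Assume $\rho<1$, or assume $\mathsf H(\sigma\rho)$ with $\rho$ polynomial. With $\widehat O(n^{3\varepsilon}N^{1+\alpha'})$ probes we can build a word of multiplicity $n^{o(1)}$ in which every simple path $Q$ with $\ell(Q)\le\rho$ has a route of length $\widehat O(\ell(Q))$.*

*Proof.* If $\rho<1$, list each vertex once. Otherwise, first build a word $\mathcal W^-$ for $\rho/\Lambda$.

Maintain a word $\mathcal W$ and prices $p$ such that every simple path with $\ell\le\rho$ and $p\le1$ has a route in $\mathcal W$. Initially $p\equiv2$ and $\mathcal W$ is empty.

Apply Lemma 6.3. Replace $p$ by $p'$, and replace $\mathcal W$ by the concatenation, in cluster order, of

$$\mathcal W^-|_{C_i}\quad\mathcal W|_{C_i}\quad C_i\quad h^i\quad C_i\quad\mathcal W|_{C_i}.$$

Here $C_i$ stands for a list of its vertices, and the ports of $h^i$ are its whole support.

To check the invariant, it suffices to route each subpath $Q_i$. Write $\nu_v=h_v^i/c_v$. There are three cases.

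1. If $\ell(Q_i)\le\rho/\Lambda$, use $\mathcal W^-|_{C_i}$.
2. If $\nu(Q_i)\le1/2$, then its old price is at most one by (6). Use $\mathcal W|_{C_i}$.
3. Otherwise, lay out intervals of lengths $\nu_v$ in path order. Choose $t$ uniformly in $[0,1/4]$, and let $x,x'$ be the vertices at positions $t$ and $\nu(Q_i)-t$. Jump from $x$ to $x'$ through the hub. The parts strictly before $x$ and strictly after $x'$ have old price at most $3/4$, so route them in the two copies of $\mathcal W|_{C_i}$.

In the third case, an entrance or exit at $v$ is used with probability at most $4\nu_v$, as required. The jump has length $\widehat O(\rho)=\widehat O(\ell(Q_i))$.

After $O(\log\log n)$ steps, $c\cdot p\le1$, so every simple path has price at most one. Over all length scales there are $O((\log\log n)^2)$ steps. Each multiplies the multiplicity bound by $O(\kappa)$, and adds $n^{o(1)}$ to the ratio of route length to path length. Both quantities remain $n^{o(1)}$. ∎

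### 6.3 Proof of Theorem 6

We show that the word for $\rho$ yields $\mathsf H(n^\varepsilon\rho)$. Starting from $\rho=1/2$, each stage then multiplies the radius by $n^{\varepsilon-o(1)}$. Constantly many stages reach any polynomial radius, so the slack remains $n^{o(1)}$.

Let $R\le n^\varepsilon\rho$, and repeat the word $g=\lceil n^\varepsilon\rceil+1$ times. Add a source leading to all copies of $s$, and a sink reached from all copies of $t$.

A simple path of length at most $R$ splits greedily into at most $g$ vertex-disjoint subpaths of length at most $\rho$, joined by single arcs. Routing them in successive repetitions gives a route of length at most $R'=\widehat O(R)$.

Using fresh capacities in each repetition would lose a factor $g$ in congestion. We avoid this by multiplicative weights. Give each node $e$ of the unrepeated word a weight $m_e$, initially one, and put

$$y_e=\frac{k\,m_e}{c_e|m|}.$$

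Add $R'y_e$ to the length of every arc entering a repetition of $e$. Apply Theorem 5 with radius $2R'$ and target $k$.

**A cut.** If the call returns prices $\pi$, every route has $y$-price or $\pi$-price at least one. Define

$$p_v=\frac4{c_v}\left(\sum_ec_ey_e+\sum_{e'}c_{e'}\pi_{e'}\right),$$

where $e$ and $e'$ range over the nodes belonging to $v$ in the unrepeated and repeated words, respectively.

A route uses the nodes belonging to $v$ in only one repetition. Taking expectations over the route therefore gives $p(Q)\ge1$ for every $s$–$t$ path of length at most $R$. The cost of $p$ is at most $8k$, so we may stop.

**A flow.** Otherwise, let $\beta$ be the slack. Let $x_e$ be the total load on the repetitions of $e$, divided by $c_e$. The congestion and length guarantees give

$$x_e\le\beta g,\qquad\sum_em_ex_e\le2\beta|m|.$$

Multiply $m_e$ by $1+x_e/(\beta g)\ge2^{x_e/(\beta g)}$ and repeat. The total weight grows by a factor at most $1+2/g$ per call, so it is still polynomial after $g\lceil\log n\rceil$ calls. Hence the average of these flows has $x_e=O(\beta)$ for every $e$.

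Map the average flow back to $G$. For each hub, sum the traffic through all its letters and route it using Definition 6.1. Multiplicities are $n^{o(1)}$, and each vertex lies in $n^{o(1)}$ clusters. The resulting flow has value $k$, congestion $n^{o(1)}$ and total length $\widehat O(Rk)$. Keep its shorter half and double it.

There are $\widehat O(n^\varepsilon)$ calls to Theorem 5, each on $\widehat O(n^\varepsilon N)$ terminals. Since $\alpha'\le1$, this gives the claimed probe bound. ∎

## 7 Exact Solutions and Demand Queries

### 7.1 Proof of Theorem 3

We reduce minimum-cost flow to $n^{o(1)}$ flow-or-cut calls. Let $\beta$ be their slack.

First remove capacities. Replace an arc $uv$ of capacity $c$ by a new vertex with demand $c$, reached from $u$ at length $\ell_{uv}$ and from $v$ at length zero. Add $c$ to the supply of $v$. Also join a new root to every vertex, in both directions, by arcs of a polynomial length $H$ too large to be used by an optimal flow.

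For supplies $b$, the dual maximises $b\cdot z$ subject to

$$\lambda_e:=\ell_e-z_u+z_v\ge0\qquad(e=uv).$$

Maintain a feasible $z$ within $\Gamma$ of optimal. Initially $z=0$ and $\Gamma$ is a polynomially bounded power of two.

An *attempt* starts with $f=0$ and makes at most $M=O(\beta\log n)$ steps. Let $k$ be the total excess not yet routed. Form a network with:

- the original arcs, at lengths $\lambda_e$;
- their reverses, with length zero and capacities $f_e$;
- zero-length source and sink arcs, with capacities equal to the excesses and deficits.

Call flow-or-cut with target $k/4$ and radius $R=\Gamma/(Mk)$.

If it returns a flow, divide it by $\beta$ and augment $f$. This multiplies $k$ by $1-1/(4\beta)$ and increases $\sum_ef_e\lambda_e$ by at most $\Gamma/(4M)$.

If it returns a cut $p$, let $\zeta$ be the potential from Lemma 3.4. Write $x$ for the vector of signed excesses. Then

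$$b\cdot\zeta=x\cdot\zeta+\sum_{e=uv}f_e(\zeta_u-\zeta_v)\ge k-2c\cdot p\ge k/2.$$

The potential $z+R\zeta/2$ is feasible and improves the objective by at least $\Gamma/(4M)$. Adopt it and begin a new attempt. This can happen at most $4M$ times for a given $\Gamma$.

Some attempt therefore completes all $M$ steps. We choose $M$ so that it ends with $k\le1/(16H)$. Root arcs have $\lambda_e\le2H$, so routing the remainder through the root gives a feasible flow with duality gap at most $\Gamma/4+1/4$. For $\Gamma\ge1$, we may thus halve $\Gamma$.

After the phase $\Gamma=1$, the gap is at most $1/2$. By integrality, the optimum on the known arcs is the true optimum. For $t$ uniform in $[0,1)$, the potential $\lfloor z+t\rfloor$ is feasible and has expected objective $b\cdot z$. Some $t$ therefore gives an integral optimal dual solution.

By Theorem 6, we used $\widehat O(n^{3\varepsilon}N^{1+\alpha'})$ probes. This holds for every fixed $\varepsilon>0$. Letting $\varepsilon$ tend to zero sufficiently slowly shows that $\alpha'$ is admissible. ∎

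**Corollary 7.1.** *Minimum-cost flow can be solved deterministically with $\widehat O(N)$ probes.*

*Proof.* The exponent $1$ is admissible. By Theorem 3, so is $1/j$ for every fixed $j$. Let $j$ grow sufficiently slowly with $n$. ∎

### 7.2 Proofs of Theorems 1 and 2

A *threshold test* asks bidder $i$ for an item $j$ with $v_{ij}\ge t_j$, where the $t_j$ are integers. If some $t_j\le0$, no query is needed. Otherwise, one demand query at prices $t_j-1/2$ answers the test, however ties are broken.

**Allocation and prices.** We use bit scaling [Gab85]. Let $v^{(h)}_{ij}=\lfloor v_{ij}/2^h\rfloor$. Suppose we have an optimal perfect matching for $v^{(h+1)}$, with integral dual variables $u_i,p_j$. Initially all these values are zero. Put

$$\ell_{ij}=2u_i+1+2p_j-v_{ij}^{(h)}\ge0.$$

The previous matching has total length at most $n$.

Create a hidden arc from bidder $i$ to item $j$ whenever $\ell_{ij}\le n$. Add a public arc of length $n+1$ for every such pair of a bidder and an item, whether or not the hidden arc exists. Give bidders unit supply and items unit demand.

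A probe costs one threshold test, plus $O(\log n)$ tests to find the returned length. Corollary 7.1 gives an optimal matching and a potential $z$. The new dual variables are $2u_i+1-z_i$ and $2p_j+z_j$.

After $O(\log(2W))$ scales, we have an optimal matching $M$ with $u_i+p_j\ge v_{ij}$ for all pairs, and equality on $M$. Shift the dual variables in opposite directions so that $\min_jp_j=0$. Then all $u_i,p_j$ lie in $[0,W]$, and $p$ is Walrasian.

**VCG payments.** These are given by the least Walrasian prices [Leo83]. For $x\ge0$, the prices $p-x$ are Walrasian exactly when

$$x_j\le p_j\qquad\text{and}\qquad x_j\le x_{M(i)}+(u_i+p_j-v_{ij})$$

for all $i,j$. The largest such $x$ is a single-source distance vector with nonnegative lengths. Lemma 3.3 computes it with $O(n\log n\log(nW))$ threshold tests. This proves Theorem 2.

**Unweighted graphs.** Let $v_{ij}\in\{0,1\}$ indicate the edges. A threshold test asks for a neighbour in a given set, and one demand query placing that set first answers it. The value-one pairs of $M$ form a maximum matching. The vertices with positive dual variables form a vertex cover of no larger size. This proves Theorem 1. ∎
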